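\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\pimax}{\pi_{\max}}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\RE}{RE}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dist}{dist}
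\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\Var}{Var}

\title{\textsc{Scaling limits of Markov chain trees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Markov chain on $n$ states defines a random rooted spanning tree, in which the weight of a tree is the product of the transition probabilities along its edges. Uniform spanning trees, $p$-trees and descent-biased trees are all of this form. We describe the scaling limits of these trees under one assumption: the depth of a typical vertex is much larger than $\tmix\log n$. No reversibility, symmetry or bound on the degrees is required. Every subsequential limit is a mixture of inhomogeneous continuum random trees, whose parameters are read off from a random spanning forest. The limit is the Brownian tree if and only if a simple condition on the intersections of three independent trajectories holds. For chains with small transition probabilities, we compute the parameters from the stationary distribution. As an application, the uniform spanning tree of a regular graph has the Brownian limit whenever the relaxation time is $o(n^{2/7})$, and this threshold is optimal.
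\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

\paragraph{The model.}
Let $P$ be an irreducible aperiodic transition matrix on a set $V$ of size $n\ge2$, with stationary distribution $\pi$. If $t$ is a rooted tree on $V$, write $\rho$ for its root and $\pa(x)$ for the parent of $x\neq\rho$. The \emph{Markov chain tree} of $P$ is the random rooted tree $\cT$ such that
\[
 \bP(\cT=t)\ \propto\ \prod_{x\ne\rho}P(x,\pa(x))\,.
\]
Since diagonal entries play no role, this covers arbitrary weights on a strongly connected directed graph. The lazy random walk on a graph gives the uniform spanning tree. The chain $P(x,y)=p_y$, which is an i.i.d.\ sequence, gives the \emph{$p$-tree}. The weights $P(i,j)=1/n$ for $j<i$ and $P(i,j)=q/n$ for $j>i$, with $q\in(0,1]$, give the descent-biased trees studied by Dubach, Th\'evenin and Wagner \cite{DTW}, who suggest approaching their model through Wilson's algorithm.

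\paragraph{Scaling limits of random spanning trees.}
Aldous \cite{Ald93} showed that the uniform spanning tree of the complete graph rescales to the Brownian Continuum Random Tree (CRT). The same limit was obtained by Peres and Revelle \cite{PR} for high-dimensional vertex-transitive graphs, by Schweinsberg \cite{Sch} for the four-dimensional torus, and by Archer and Shalev \cite{AS} for dense graphs; see also \cite{ANS}. Among non-reversible models, \cite{DTW} obtains it for descent-biased trees with fixed $q$, by means of generating functions.

The CRT is not the only possibility. Camarri and Pitman \cite{CP} determined all limits of $p$-trees with $\max p\to0$. These are the \emph{inhomogeneous continuum random trees}, in which heavy vertices survive as branch points of infinite degree, called \emph{hubs}; see also \cite{AP}. That result concerns chains which mix in a single step. The purpose of this paper is to extend it to all chains whose mixing time, up to a logarithmic factor, is small compared with the distances in their tree.

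\subsection{Main results: the scaling limit}

We consider a sequence of chains with $n\to\infty$, and usually omit the index $n$. Set
\[
 \sep(t):=\max_{x,y}\Big(1-\frac{P^t(x,y)}{\pi(y)}\Big),\qquad
 \tmix:=\min\{t:\sep(t)\le1/2\},\qquad L^*:=\tmix\lceil\log_2(2n)\rceil\,.
\]
For reversible chains, $\tmix$ is within a constant factor of the total variation mixing time. For independent stationary chains $X,Y,Z$, set
\[
 I_2(t):=\bP\big(X[0,t]\text{ meets }Y[0,t]\big),\qquad
 I_3(t):=\bP\big(X[0,t]\text{ meets both }Y[0,t]\text{ and }Z[0,t]\big),
\]
where two paths \emph{meet} if they have a common vertex. Our assumption is the following.
\begin{itemize}
\item[(H)] There are integers $L=L_n\ge1$ with $\sep(L)\le I_2(L)/2$, such that the depth in $\cT$ of an independent vertex with law $\pi$, divided by $L$, tends to infinity in probability.
\end{itemize}
Since $I_2(t)\ge1/n$, every $L\ge L^*$ satisfies the first requirement. So (H) holds as soon as the typical depth is much larger than $\tmix\log n$. By Lemma~\ref{lem:depth}, this is automatic when $(\tmix\log n)^3\pimax\to0$, where $\pimax:=\max_x\pi(x)$.

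Let $\Theta$ be the set of sequences $\theta_1\ge\theta_2\ge\dots\ge0$ such that $\theta_0^2:=1-\sum_{i\ge1}\theta_i^2\ge0$. It is compact for pointwise convergence.

\begin{definition}[The tree $\bT_\theta$, \cite{CP,AP}]
Let $\theta\in\Theta$. Take a Poisson process with intensity $\theta_0^2$ on $\{(u,v):0<v<u\}$, and for each of its points call $u$ a cutpoint with joinpoint $v$. For each $i\ge1$, take an independent Poisson process with rate $\theta_i$ on $(0,\infty)$; each of its points but the first is a cutpoint, with the first one as its joinpoint. Let $u_1<u_2<\cdots$ be all the cutpoints. The tree $\bT_\theta$ is built from the segment $[0,u_1]$ by successively gluing each $(u_k,u_{k+1}]$ at the joinpoint of $u_k$. Its root is $u_0:=0$ and its marked points are $u_1,u_2,\dots$
\end{definition}

The tree $\bT_{(0,0,\dots)}$ is the CRT. We fix probability measures $\mu\le C\pi$ on $V$, with $C$ independent of $n$; the main example is $\mu=\pi$. Let $x_0:=\rho$ and let $x_1,x_2,\dots$ be i.i.d.\ with law $\mu$. We write $b^{-1}\cdot\cT\to\Xi\cdot\bT_\theta$ if, for every $k$,
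\[
 \big(b^{-1}\dist_\cT(x_i,x_j)\big)_{0\le i,j\le k}\longrightarrow\big(\Xi\,\dist_{\bT_\theta}(u_i,u_j)\big)_{0\le i,j\le k}
\]
in distribution. Here $(\Xi,\theta)$ may be random, and the tree is then sampled conditionally on it. When $\theta_0>0$ or $\sum\theta_i=\infty$, this is convergence for the Gromov--Prokhorov topology. In the remaining case the glued branches do not become short, and the limit is a dendron in the sense of Elek and Tardos \cite{ET}; see \cite[Appendix~A]{DTW} for both notions.

Finally, for $\eps\in(0,1)$, let $\cF_\eps$ be the random rooted spanning forest of $V$ with
\[
 \bP(\cF_\eps=f)\ \propto\ \eps^{\#\text{roots of }f}\prod_{x\text{ not a root}}(1-\eps)P(x,\pa(x))\,.
\]

\begin{theorem}\label{th:main}
Assume (H). There are numbers $b=b_n>0$ such that every subsequence has a further subsequence along which
\[
 b^{-1}\cdot\cT\longrightarrow\Xi\cdot\bT_\theta
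\]
for some random $(\Xi,\theta)\in(0,\infty)\times\Theta$. More precisely, there are deterministic $\eps=\eps_n$ and $a=a_n$ with the following property. If $p_1\ge p_2\ge\cdots$ are the $\pi$-masses of the components of $\cF_\eps$ and $\sigma^2:=\sum p_i^2$, then $\big(a/(b\sigma),(p_i/\sigma)_{i\ge1}\big)$ is tight in $(0,\infty)\times\Theta$, and $(\Xi,\theta)$ is its subsequential limit in distribution.
\end{theorem}

Every deterministic $\theta\in\Theta$ occurs, already for $p$-trees. Unlike for $p$-trees, mixtures cannot be avoided.

\begin{remark}
Let $p$ give mass $n^{-1/2}$ to each of two states $v,v'$, and equal masses to the others. Take $P(x,\cdot)=p$ for $x\ne v$, and $P(v,\cdot)=\frac12\delta_{v'}+\frac12p$. Expanding the factor of $v$ shows that $\cT$ is, with probability $\frac12+o(1)$ each, a $p$-tree or the analogous tree with $v$ merged into $v'$. Thus $\theta$ equals $(1/\sqrt3,1/\sqrt3,0,\dots)$ or $(2/\sqrt5,0,\dots)$, each with probability $\frac12$.
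\end{remark}

Our second main result describes exactly the universality class of the CRT under (H).

\begin{theorem}\label{th:brownian}
Assume (H). Some deterministic rescaling of $\cT$ converges to the CRT if and only if
\begin{equation}\label{eq:criterion}
 I_3(L)=o\big(I_2(L)^{3/2}\big)\,.
\end{equation}
\end{theorem}

The criterion involves only ordinary trajectories, without loop-erasure. We show in Lemma~\ref{lem:hub} that $I_3=\cO(I_2^{3/2})$ for every Markov chain, and that $I_3=\cO(I_2^2)$ for vertex-transitive ones. In particular, under (H), vertex-transitive chains always have the Brownian limit.

\subsection{Complementary results: explicit limits and uniform spanning trees}

When no single transition is likely, the limit depends only on $\pi$. Let $\omega$ be the largest entry of $P$ and of its time reversal. Let $\pi_1\ge\pi_2\ge\cdots$ be the ranked values of $\pi$, and $\|\pi\|^2:=\sum\pi_i^2$.

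\begin{theorem}\label{th:explicit}
If $(\tmix\log n)^3\,\omega\to0$ and $\pi_i/\|\pi\|\to\theta_i$ for each $i\ge1$, then $\|\pi\|\cdot\cT\to\bT_\theta$.
\end{theorem}

For the simple random walk on a graph, $1/\omega$ is the minimum degree and $\pi$ is proportional to the degrees, which may be arbitrarily inhomogeneous.

In the next statement, $\cT$ is the uniform spanning tree of a connected simple graph, $P$ is the lazy random walk, and $\trel$ is the inverse of its spectral gap.

\begin{theorem}\label{th:graphs}
\begin{enumerate}[label=(\roman*)]
\item Suppose that $\trel=\cO(1)$ and $\pimax(\log n)^6\to0$. Then (H) holds, and some rescaling of $\cT$ converges to the CRT if and only if $\max_x\deg(x)^2=o\big(\sum_x\deg(x)^2\big)$.
\item If the graphs are regular and $\trel=o(n^{2/7})$, then some rescaling of $\cT$ converges to the CRT.
\item There are $5$-regular graphs with $\trel=\cO(n^{2/7})$ for which no rescaling of $\cT$ converges to the CRT. They satisfy (H), and every subsequential limit has a hub with positive probability.
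\end{enumerate}
\end{theorem}

\subsection{Organization of the paper}

Section~\ref{sec:tools} contains three tools valid for all chains: a way of running Wilson's algorithm with loops erased backwards, a moment bound for the capacity of a trajectory, and a comparison between $\cT$ and $\cF_\eps$. In Section~\ref{sec:limit}, we glue the components of $\cF_\eps$ along a $p$-tree and couple the result with $\cT$, which proves Theorem~\ref{th:main}. Theorems~\ref{th:brownian} and~\ref{th:explicit} are proved in Section~\ref{sec:identify}, and Theorem~\ref{th:graphs} in Section~\ref{sec:graphs}.

\subsection{Discussion}

\paragraph{Open questions.}
We do not know which laws of $(\Xi,\theta)$ can occur in Theorem~\ref{th:main}. Also, all our statements concern distances between sampled points. Convergence for the Gromov--Hausdorff--Prokhorov topology, known in the settings of \cite{ANS,AS}, cannot follow from (H) alone, since $\bT_\theta$ need not be compact. It would be interesting to find the exact additional condition.

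\paragraph{Related work.}
Cutting a trajectory into nearly independent pieces is the method of \cite{PR,Sch}, where the pieces are compared with the vertices of a complete graph. It is also used in \cite{ABW} to study the Aldous--Broder chain on regular graphs in the transient regime. These arguments need the pieces to have nearly equal capacities, which fails in the presence of hubs. They also use local cut times, on which (H) gives no direct information. We instead compare $P$ with a perturbation of itself, and we replace cut times by Lawler's reversal of loop-erasure \cite{Law}.

Replacing the root by a small killing rate is likewise a known device for undirected graphs \cite{PR,Sch,MNS}, where it is justified by stochastic domination. Proposition~\ref{prop:trunk} is a substitute that does not need reversibility. The forests $\cF_\eps$ are studied in \cite{AG}, and our gluing lemma is an instance of Pitman's calculus of coalescent forests \cite{Pit}. A description by components assembled along a $p$-tree appears in \cite{DTW} for descent-biased trees with $q=a/n$. Condition \eqref{eq:criterion} has the form of the Silverman--Brown condition for Poisson limits of $U$-statistics \cite{SB}. Finally, the bound $\trel^{3/4}\sqrt n$ on intersection times in regular graphs, which underlies the exponent $2/7$, is due to Ben-Hamou, Oliveira and Peres \cite{BOP}.

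\subsection{Notation}

We write $X[s,t]$ both for the path $(X_s,\dots,X_t)$ and for its set of vertices. The hitting time of $A\subseteq V$ is $H_A:=\min\{t\ge0:X_t\in A\}$. Concatenation of paths is denoted by $\oplus$, the number of vertices of a self-avoiding path $\gamma$ by $|\gamma|$, and its initial part up to the vertex $z$ by $\gamma[..z]$. The norm $\|\cdot\|$ is the Euclidean one. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

We use the standard facts that $\sep$ is non-increasing, submultiplicative, unchanged by time reversal, and dominates the total variation distance to $\pi$ (see \cite{LP}). In particular $\sum_{t\ge0}\sep(t)\le2\tmix$.

\section{Loop-erasure, intersections and spanning forests}\label{sec:tools}

\subsection{Wilson's algorithm and reverse erasure}

Let $\LE$ denote chronological loop-erasure. Let $\RE$ denote \emph{reverse erasure}: reverse the path, apply $\LE$, and reverse again. We call $\LE(X[0,t])$ the \emph{stack} at time $t$, with $X_0$ at the bottom and $X_t$ at the top. Both erasures are subsequences of the original path. Hence, if a vertex of the stack is visited only after time $s$, then all vertices above it are visited after time $s$.

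The subtree or subforest \emph{spanned} by some vertices is the union of their paths to the roots. Wilson's algorithm \cite{Wil} states the following. Given the subtree $A$ of $\cT$ spanned by some vertices, the path from another vertex $x$ to $A$ is distributed as $\LE(X[0,H_A])$ with $X_0=x$. The same holds for $\cF_\eps$, starting from $A=\emptyset$, if the chain dies with probability $\eps$ before each step; a vertex where it dies becomes a root. Note that $\cF_\eps\to\cT$ in distribution as $\eps\to0$.

The first lemma rests on a counting identity of Lawler \cite[Section~7.2]{Law}.

\begin{lemma}\label{lem:reverse}
Let $A\subseteq V$, and let $\gamma$ be a self-avoiding path outside $A$. Let $Y$ be the chain started at the end of $\gamma$, run for a fixed number of steps, and stopped if it hits $A$; call $e$ its final time. Let $z$ be the first vertex of $\gamma$ that belongs to $Y[0,e]$, and $r$ the time of the last visit to $z$. Then
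\[
 \LE(\gamma\oplus Y)=\gamma[..z]\oplus\LE(Y[r,e])\quad\text{has the same law as}\quad\gamma[..z]\oplus\RE(Y[r,e])\,.
\]
Moreover, $\LE(Y)$ and $\RE(Y)$ have the same law.
\end{lemma}

\begin{proof}
Give formal weights $W(x,y)$ to the directed edges, and let $\beta$ be a self-avoiding path. Decomposing at last visits and applying Cramer's rule, the total weight of the paths with loop-erasure $\beta$ is $W(\beta)\det(I-W)_{V\setminus\beta}/\det(I-W)$. By transposition, the same formula holds for reverse erasure. So among the paths with a given starting point and a given multiset of directed edges, as many have loop-erasure $\beta$ as have reverse erasure $\beta$.

Given $Y[0,r]$ and the edge multiset of $Y[r,e]$, the path $Y[r,e]$ is uniform among the paths from $z$ with this multiset. Indeed, all of them have the same probability, avoid $\gamma[..z]$ after their start, and never leave a vertex of $A$. This gives the first claim. The second one follows by conditioning on the edge multiset of $Y$.
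\end{proof}

We will also use the following result of Lyons, Peres and Schramm \cite[Lemma~1.2, Remark~1.3 and Lemma~4.1]{LPS}.

\begin{lemma}\label{lem:LPS}
Let $X,Y$ be independent chains with the same transition matrix and arbitrary starting points. Suppose that both are killed on entering a given non-empty set, or both are killed at a given constant rate. For any path $\beta$ ending at $X_0$,
\[
 \bP\big(Y\text{ meets }\LE(\beta\oplus X)\big)\ge2^{-8}\,\bP(Y\text{ meets }X)\,.
\]
\end{lemma}

The next lemma gives the sufficient condition for (H) announced in the introduction.

\begin{lemma}\label{lem:depth}
If $L\ge L^*$ and $L^3\pimax\to0$, then (H) holds with this $L$.
\end{lemma}

\begin{proof}
Fix $m\ge1$, and let $A_t$ consist of the lowest $m$ vertices of the stack at time $t$, or all of them if there are fewer. Then $\bP(X_{t+L}\in A_t)\le m\pimax+\sep(L)\le2m\pimax$. Suppose that $X_{t+L}\notin A_t$ for all $t\in[s,s+mL)$. By induction on $j\le m$, the lowest $j+1$ vertices of the stack exist and stay fixed during $[s+jL,s+mL]$. Indeed, if this holds for some $j<m$, then these vertices are not visited during $[s+(j+1)L,s+mL]$.

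So at any time after $mL$, the stack has at most $m$ vertices with probability at most $2m^2L\pimax$. Letting $\eps\to0$ in Wilson's algorithm, each vertex has depth less than $m$ in $\cT$ with probability at most $2m^2L\pimax$. Take for $m$ any fixed multiple of $L$.
\end{proof}

\subsection{The capacity of a trajectory}

For a probability vector, $\sum p_i^3\le(\sum p_i^2)^{3/2}$. We now prove an analogue for trajectories. The point is that the vertices from which the chain is likely to gain a large capacity form a set of small capacity.

\begin{lemma}\label{lem:hub}
Let $X$ be stationary, and let $\zeta$ be a constant or an independent geometric time. Put $\kappa(A):=\bP(X[0,\zeta]\text{ meets }A)$, $g:=\kappa(X[0,\zeta])$ and $I:=\bE[g]$. For $\lambda>0$ and $\beta\in(0,1)$, let $S:=\{y:\bP(g\ge\lambda\mid X_0=y)>\beta\}$. Then, for all $j\ge1$,
\begin{equation}\label{eq:hub}
 \kappa(S)\le\frac{2I}{\beta\lambda}\qquad\text{and}\qquad
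 \bP\big(\kappa(X[0,\zeta]\setminus S)\ge2j\lambda\big)\le\beta^{j-1}\frac I\lambda\,.
\end{equation}
Consequently $\bE[g^r]\le C_rI^{(r+1)/2}$ for $r\ge1$, with $C_r$ depending only on $r$. In particular $I_3(t)\le C_2I_2(t)^{3/2}$.
\end{lemma}

\begin{proof}
The function $\kappa$ is increasing and subadditive. If $\zeta$ is constant, the Markov property at $H_S$ gives
\[
 \beta\kappa(S)\le\bP\big(\kappa(X[0,2\zeta])\ge\lambda\big)\le2I/\lambda\,.
\]
If $\zeta$ is geometric, it gives $\beta\kappa(S)\le\bP(g\ge\lambda)\le I/\lambda$.

Let $t_0:=0$, and let $t_i$ be the first $t\ge t_{i-1}$ such that $\kappa(X[t_{i-1},t]\setminus S)\ge\lambda$. Every $y\notin S$ has $\kappa(\{y\})<\lambda$, so $\kappa(X[t_{i-1},t_i]\setminus S)<2\lambda$. The event in \eqref{eq:hub} therefore implies $t_j\le\zeta$. We have $\bP(t_1\le\zeta)\le I/\lambda$. For $i\ge1$ we have $X_{t_i}\notin S$, hence $\bP(t_{i+1}\le\zeta\mid t_i\le\zeta)\le\beta$. This proves \eqref{eq:hub}.

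Taking $\lambda=\sqrt I$ and $\beta=1/2$ yields $\bP(g\ge(4+2j)\sqrt I)\le2^{1-j}\sqrt I$. Since also $\bE[g^r;g<6\sqrt I]\le(6\sqrt I)^{r-1}I$, the moment bound follows.
\end{proof}

For a vertex-transitive chain, the choice $\lambda=2I$ and $\beta=1/2$ makes $S$ empty, so that $I_3=\cO(I_2^2)$.

From now on, $L$ satisfies $\sep(L)\le I_2(L)/2$. We abbreviate $I_2:=I_2(L)$ and $I_3:=I_3(L)$, and we define the time scale
\[
 T:=L/\sqrt{I_2}\,.
\]
A \emph{block} is a portion of a trajectory with $L$ steps. Two blocks that lie in independent chains, or at least $L$ steps apart in one chain, meet with probability $\cO(I_2)$ if the chains start from $\pi$ or $\mu$. Here is a converse.

\begin{lemma}\label{lem:blocks}
Let $S\subseteq V$ be such that two independent stationary blocks meet in $S$ with probability at least $\delta I_2$. In each of two independent stationary chains, choose $m\le T/L$ blocks, at least $L$ steps apart from each other. Then a block of the first family meets a block of the second in $S$ with probability at least $c\delta^2m^2I_2-mI_2$.
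\end{lemma}

\begin{proof}
Up to an error $2m\sep(L)\le mI_2$, the blocks are independent. The number of pairs that meet in $S$ then has mean at least $\delta m^2I_2$. Its second moment is at most $m^2I_2+2m^3I_3+m^4I_2^2\le Cm^2I_2$, by Lemma~\ref{lem:hub}. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{From the tree to the forests}

Let $t$ be a rooted tree on a subset $A\subseteq V$. For a rooted spanning forest $f$, write $t\sqsubseteq f$ if the root of $t$ is a root of $f$, and all other vertices of $A$ have the same parent in $t$ and in $f$.

\begin{proposition}\label{prop:trunk}
For all such $t$ and all $\eps\in(0,1)$,
\[
 \bP(t\sqsubseteq\cT)\ge\exp\big(-\eps(\bE_\pi[H_A]+2\tmix)\big)\,\bP(t\sqsubseteq\cF_\eps)\,.
\]
\end{proposition}

\begin{proof}
Put $z=1-\eps$. By the matrix-tree theorem, $\bP(t\sqsubseteq\cF_\eps)$ is the product of the transition probabilities along $t$, multiplied by
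\[
 \phi(z):=(1-z)z^{|A|-1}\frac{\det(I-zP)_{V\setminus A}}{\det(I-zP)}\,.
\]
Expanding the logarithms of the determinants into traces,
\[
 \frac{\phi'(z)}{\phi(z)}=\frac{|A|-1}z-\sum_{j\ge1}z^{j-1}(1-c_j),\qquad\text{where }c_j:=\sum_{x\in V}\bP_x(X_j=x,\,H_A\le j)\,.
\]
The Markov property at $H_A$ gives $c_j\ge\bE_\pi[1-\sep(j-H_A);\,H_A\le j]$. Hence $\sum_j(1-c_j)^+\le\bE_\pi[H_A]+2\tmix$. It remains to integrate $\phi'/\phi$ between $1-\eps$ and $1$.
\end{proof}

To apply this, let $h:=\bE_\pi[H_A]$, and let $\nu(A)$ be the probability that the stationary chain killed at rate $\eps$ dies without hitting $A$. The expected number of steps before it dies or hits $A$ is at most $\nu(A)/\eps$. The definition of $\tmix$ gives $\max_x\bE_x[H_A]\le h+2\tmix$. Therefore
\begin{equation}\label{eq:hit}
 h\le\nu(A)\big(1/\eps+2\tmix+h\big)\,.
\end{equation}

\begin{corollary}\label{cor:TV}
Let $x_1,\dots,x_{k+1}$ be independent vertices, with $x_{k+1}$ of law $\pi$. The total variation distance between the marked subforests spanned by $x_1,\dots,x_k$ in $\cT$ and in $\cF_\eps$ is at most
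\[
 3\,\bP(x_1,\dots,x_{k+1}\text{ are not all in one component of }\cF_\eps)+4\eps\tmix\,.
\]
\end{corollary}

\begin{proof}
Let $A$ be the subforest spanned by $x_1,\dots,x_k$ in $\cF_\eps$. By Proposition~\ref{prop:trunk}, the distance is at most
\[
 \bP(A\text{ is not connected})+\bE[\min(1,\eps h)]+2\eps\tmix\,.
\]
By \eqref{eq:hit}, $\min(1,\eps h)\le2\nu(A)+2\eps\tmix$. By Wilson's algorithm, $\bE[\nu(A)]$ is the probability that $x_{k+1}$ is not connected to $A$.
\end{proof}

\begin{corollary}\label{cor:small}
Under (H), we have $I_2\to0$.
\end{corollary}

\begin{proof}
Suppose that $I_2\ge c$ along a subsequence. Take $\eps=1/(2L)$, and let $\gamma$ be the path from a $\pi$-distributed vertex to its root in $\cF_\eps$. Lemma~\ref{lem:LPS} gives $\bE[1-\nu(\gamma)]\ge c$, and $\bE|\gamma|\le2L$. So, with probability bounded below, $\nu(\gamma)\le1-c$ and $|\gamma|\le CL$. Since $\tmix\le L$, such a path has $\bE_\pi[H_\gamma]\le CL$ by \eqref{eq:hit}. By Proposition~\ref{prop:trunk}, the depth in $\cT$ is at most $CL$ with probability bounded below. This contradicts (H).
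\end{proof}

\section{The scaling limit for a rapidly mixing chain}\label{sec:limit}

In this section we prove Theorem~\ref{th:main}. We assume (H). Using Corollary~\ref{cor:small}, we choose $N=N_n\to\infty$ so slowly that $N^2\sqrt{I_2}\to0$ and that the typical depth divided by $NL$ still tends to infinity in probability. Set
\[
 \eps:=N/T,\qquad\text{so that}\qquad \eps L=N\sqrt{I_2}=o(1/N)\,.
\]
A \emph{stretch} is a stationary path $X[0,\zeta]$, where $\zeta$ is independent of $X$ and $\bP(\zeta=j)=\eps(1-\eps)^j$ for $j\ge0$. A \emph{long loop} is a pair of visits to the same vertex, at least $2L$ steps apart. A union bound over pairs of blocks gives
\begin{equation}\label{eq:stretch}
 \bP(\text{two independent stretches meet})\le CN^{-2},\qquad\bP(\text{a stretch has a long loop})\le CN^{-2}\,.
\end{equation}

\subsection{The glued tree}

We first recall the results of Camarri and Pitman \cite{CP}. Let $p$ be a finite positive probability vector, ranked in non-increasing order, and put $\sigma=\|p\|$. Let $Y_0,Y_1,\dots$ be i.i.d.\ with law $p$. Let $R_1<R_2<\cdots$ be the \emph{repeat times}, that is, the $j$ such that $Y_j\in\{Y_0,\dots,Y_{j-1}\}$. Take $Y_0$ as the root, and make $Y_j$ a child of $Y_{j-1}$ whenever $j\ge1$ is not a repeat time.
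\begin{itemize}
\item[(P1)] Each rooted tree is obtained with probability $\prod_{i\ne\rho}p_{\pa(i)}$. The variables $Y_{R_k-1}$, $k\ge1$, are i.i.d.\ with law $p$ and independent of the tree.
\item[(P2)] If $p_1\to0$ and $(p_i/\sigma)_i\to\theta$, then $(\sigma R_k)_k$ converges in distribution to the sequence of cutpoints of $\bT_\theta$. The distances between $Y_0$ and the $Y_{R_k-1}$, multiplied by $\sigma$, converge jointly to those between the root and the marked points of $\bT_\theta$.
\end{itemize}

We apply this construction to the components of $\cF_\eps$, with their $\pi$-masses $p_1\ge p_2\ge\cdots$.

\begin{definition}
Let $y_0,y_1,\dots$ be i.i.d.\ with law $\pi$, independent of $\cF_\eps$, and let $Y_j$ be the component of $y_j$. The \emph{glued tree} $\cT'$ is obtained from $\cF_\eps$ by adding, for each $j\ge1$ which is not a repeat time, an edge from the root of $Y_j$ to its new parent $y_{j-1}$. The added edges are called \emph{jump edges}. We put $x_k':=y_{R_k-1}$.
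\end{definition}

\begin{lemma}\label{lem:glue}
The vertices $x'_k$ are i.i.d.\ with law $\pi$ and independent of $(\cF_\eps,\cT')$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\cT'$ is the Markov chain tree of the chain $P'$ which moves according to $P$ with probability $1-\eps$ and jumps to a $\pi$-distributed vertex with probability $\eps$. Jump edges correspond to steps of the second kind.
\item Let $\cF'_\alpha$ be obtained from $\cT'$ by deleting each jump edge independently with probability $\alpha$. Then $\cF'_\alpha$ is generated by Wilson's algorithm for the chain $P'$ in which each jump is replaced by death with probability $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\cF_\eps$ and $(Y_j)_j$, the $y_j$ are independent with laws $\pi(\cdot\mid Y_j)$, and the indices $R_k-1$ are not used for gluing. The first assertion follows from (P1). It also follows that the law of $\cT'$ is proportional to a product with a factor $(1-\eps)P(x,y)$ for each edge $(x,y)$ of $\cF_\eps$, and a factor $\eps\pi(y)$ for each jump edge $(x,y)$. This is (i).

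For (ii), fix the resulting forest and sum over the deleted edges. The sum of $\prod\pi(y)$ over all ways of joining its components into one tree equals $1$, because the probabilities in (P1) sum to $1$. Up to a constant, what remains is a factor $\eps\alpha$ per root, $\eps(1-\alpha)\pi(y)$ per jump edge, and $(1-\eps)P(x,y)$ per other edge.
\end{proof}

Let $D(y)$ be the number of vertices on the path from $y$ to its root in $\cF_\eps$. Let $m$ be the smallest integer such that $\bP(D(y_0)>m)\le1/4$, and set $B:=m+4L$. The proof of Theorem~\ref{th:main} has three ingredients.

\begin{proposition}\label{prop:sigma}
The variables $N\sigma$ are tight in $(0,\infty)$. Consequently $R_k=\cO_\bP(N)$ for each $k$.
\end{proposition}

\begin{proposition}\label{prop:LLN}
There is a deterministic $a\in[m/4,CB]$ such that, for each $K>0$,
\[
 \max_{j\le KN}\Big|\sum_{i<j}D(y_i)-ja\Big|=o_\bP(NB)\,.
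\]
\end{proposition}

\begin{proposition}\label{prop:coupling}
For all $k\ge1$ and $\delta>0$, there is $K$ such that the following holds for large $n$. The matrix of distances between the root and $x_1,\dots,x_k$ in $\cT$ can be coupled with the matrix of distances between the root and $x'_1,\dots,x'_k$ in $\cT'$ so that, with probability at least $1-\delta$, all entries differ by at most $KNL$.
\end{proposition}

We postpone their proofs and first derive the theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider the path in $\cT'$ between two of the points $\rho,x_1',\dots,x_k'$. The components that it crosses are indexed by $\cO(k)$ subintervals of $[0,R_k)$. In a crossed component $Y_j$ which appears only once before $R_k$, the path has exactly $D(y_j)$ vertices. There are at most $k$ other components, and each contributes at most $2\max_{j<R_k}D(y_j)$ vertices. By Propositions~\ref{prop:sigma} and~\ref{prop:LLN}, the length of the path is $a$ times the corresponding distance in the $p$-tree, up to an error $o_\bP(NB)$.

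With Proposition~\ref{prop:coupling}, applied to $\mu=\pi$, this shows that the typical depth in $\cT$ is $\cO_\bP(NB)$. By our choice of $N$, we must have $B/L\to\infty$. Thus $m\sim B$, and both $o_\bP(NB)$ and $NL$ are negligible compared with $b:=aN$. So the distance matrix of $b^{-1}\cdot\cT$ has the same subsequential limits as that of the $p$-tree divided by $N$.

The pair $\big(1/(N\sigma),(p_i/\sigma)_i\big)$ is tight by Proposition~\ref{prop:sigma}, and $p_1\le\sigma\to0$ in probability. Along a subsequence on which the pair converges to $(\Xi,\theta)$, we conclude by Skorokhod's representation theorem and (P2).
\end{proof}

\subsection{The masses of the components}

\begin{proof}[Proof of Proposition~\ref{prop:sigma}]
The expectation $\bE[\sigma^2]$ is the probability that $y_0$ and $y_1$ lie in the same component. By Wilson's algorithm and \eqref{eq:stretch}, it is at most $CN^{-2}$.

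For the lower bound, let $A_k$ be the subtree of $\cT'$ spanned by $x'_1,\dots,x'_k$. For $i\le k+1$, consider the event that the path from $x'_{k+2}$ to the root enters $A_{k+1}$ outside the subtree spanned by the $x'_j$ with $j\le k+1$, $j\ne i$. These $k+1$ events are disjoint and equally likely. For $i=k+1$, Wilson's algorithm describes the event as follows: of two independent stationary $P'$-chains killed on $A_k$, the second meets the loop-erasure of the first. By Lemma~\ref{lem:LPS},
\begin{equation}\label{eq:exch}
 \bP(\text{two independent stationary $P'$-chains killed on $A_k$ meet})\le\frac{2^8}{k+1}\,.
\end{equation}

Between its jumps, a stationary $P'$-chain consists of independent stationary $P$-chains. It makes $\cO_\bP(N)=o_\bP(T/L)$ jumps in $T$ steps. So with high probability, these steps contain $\lfloor T/(4L)\rfloor$ blocks without jumps, at least $L$ steps apart. The proof of Lemma~\ref{lem:blocks} with $S=V$, conditionally on the jump times, shows that two $P'$-chains meet within $T$ steps with probability at least some $c_0>0$.

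Suppose that a stationary $P'$-chain hits $A_k$ within $T$ steps with probability less than $c_0/4$. Then the event in \eqref{eq:exch} has conditional probability at least $c_0/2$ given $A_k$. So this situation has probability at most $C/k$. Outside it, the mean hitting time of $A_k$ is $\cO(T)$, because $P'$ returns to stationarity at rate $\eps\ge1/T$. The mean number of jumps before hitting $A_k$ is then $\cO(\eps T)=\cO(N)$. The path from $x'_{k+1}$ to $A_k$ has exactly $R_{k+1}-R_k-1$ jump edges, so Wilson's algorithm and Markov's inequality give
\[
 \bP(R_{k+1}-R_k>kN)\le C/k\,,
\]
with $C$ independent of $k$. Therefore
\[
 \bP(N\sigma<\delta)\le C/k+\bP\big(\sigma(R_{k+1}-R_k)\le k\delta\big)\,.
\]
By (P2) and the compactness of $\Theta$, the variables $\sigma(R_{k+1}-R_k)$ and $\sigma R_k$ are tight in $(0,\infty)$. Letting $n\to\infty$, then $\delta\to0$, then $k\to\infty$ proves the first claim, and the second follows.
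\end{proof}

\subsection{The depths inside the components}

We use the following observation. If a path has no long loop, then its stack at any time exceeds its stack at any later time by at most $2L$ vertices. Indeed, a vertex of the stack at time $t$ that is visited again later has all its visits after $t-2L$, so fewer than $2L$ vertices lie above it. The same applies to the reversed path.

\begin{proof}[Proof of Proposition~\ref{prop:LLN}]
The variable $D(y_0)$ is distributed as $D:=|\LE(X[0,\zeta])|$, where $X[0,\zeta]$ is a stretch. We first show that, for large $n$ and all $j\ge0$,
\begin{equation}\label{eq:tail}
 \bP(D>jB)\le2^{-j}+CN^{-2}\,.
\end{equation}
Let $t_j$ be the first time at which the stack has $jB+1$ vertices. Condition on $t_j\le\zeta$ and on $X[0,t_j]$. The rest of the path is a chain $Y[0,\zeta']$, with $\zeta'$ distributed as $\zeta$. The final stack consists of a part of the current one, followed by a new path $\Gamma$. By Lemma~\ref{lem:reverse}, $\Gamma$ is distributed as $\RE(Y[r,\zeta'])$ for some random time $r$.

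If $\zeta'<L$, this path has at most $L$ vertices. If $\zeta'\ge L$ and $Y[L,\zeta']$ has no long loop, it has at most $|\RE(Y[L,\zeta'])|+2L$ vertices, whatever the value of $r$. Given $\zeta'\ge L$, the path $Y[L,\zeta']$ is within $\sep(L)$ of a stretch in total variation, and the reverse erasure of a stretch has the law of its loop-erasure. Hence the conditional probability that $|\Gamma|>m+2L$ is at most $1/4+\sep(L)+CN^{-2}\le1/2$.

If $|\Gamma|\le m+2L$ and $X[0,\zeta]$ has no long loop, then the stack never has more than $jB+m+4L=(j+1)B$ vertices. Thus $\bP(t_{j+1}\le\zeta)\le\frac12\bP(t_j\le\zeta)+CN^{-2}$, which yields \eqref{eq:tail}.

Let $\bar D:=\min(D,B\lceil2\log_2N\rceil)$, and define $\bar D(y)$ likewise. Set $a:=\bE[\bar D]$. By \eqref{eq:tail}, we have $\bP(D\ne\bar D)\le CN^{-2}$ and $\bE[\bar D^2]\le CB^2$. Also $a\ge m/4$, by the definition of $m$. In Wilson's algorithm, $D(y_0)$ and $D(y_1)$ agree with two independent copies of $D$ unless the two stretches meet. So the covariance of $\bar D(y_0)$ and $\bar D(y_1)$ is $\cO(B^2N^{-2}\log^2N)$. Chebyshev's inequality now gives $\sum_{i<sN}D(y_i)=sNa+o_\bP(NB)$ for each fixed $s$. The estimate is uniform in $s\le K$ by monotonicity.
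\end{proof}

\subsection{A coupling argument}

A trajectory of $P$ is essentially a trajectory of $P'$ in which each jump has been replaced by a short path. With chronological erasure, this local change could affect the loop-erased path far into the future. With reverse erasure, its effect stays local.

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Fix $\lambda>0$, and put $\alpha:=\lambda/N$ and $\eta:=\eps\alpha=\lambda/T$. In this proof, the vertex $x_{k+1}$ has law $\pi$. We couple Wilson's algorithm for $\cF_\eta$, run from $x_1,\dots,x_{k+1}$, with Wilson's algorithm for $\cF'_\alpha$, run from $k+1$ vertices with law $\pi$.

\paragraph{The trajectories.}
Start an independent $P$-chain from each $x_i$. Independently, cut its time axis alternately into \emph{buffers} of $2L$ steps and \emph{pieces} whose numbers of steps are independent copies of $\zeta$, beginning with a buffer. After each piece, the chain dies with probability $\alpha$. At each time not belonging to a piece, it dies with probability $\eta$. Altogether, it is killed at rate $\eta$.

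There are $\cO_\bP(N)$ pieces and $\cO_\bP(T)$ steps in total. Call a vertex \emph{exceptional} if it is visited during a buffer or within $4L$ steps of one. There are $\cO_\bP(NL)$ exceptional vertices. With probability tending to $1$, the following properties hold.
\begin{itemize}
\item[(C1)] No chain dies outside a piece, and every piece has more than $4L$ steps.
\item[(C2)] The pieces coincide with independent stretches.
\item[(C3)] No exceptional vertex is visited by two different chains, or by one chain at two times at least $2L$ apart.
\end{itemize}
Property (C1) holds because $N\eps L\to0$, and (C2) can be arranged because $N\sep(2L)\to0$. For (C3), divide each chain into consecutive blocks. If (C3) fails, then a block within $6L$ steps of a buffer meets a block of another chain, or a non-adjacent block of its own chain. There are $\cO_\bP(N\cdot T/L)$ such pairs, and $N(T/L)I_2=N\sqrt{I_2}\to0$.

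We generate $\cF_\eta$ from the full chains. We generate $\cF'_\alpha$ from the stretches of (C2), with a jump between consecutive ones; this is legitimate by Lemma~\ref{lem:glue}(ii). In both algorithms, we update the stack along each piece by the reverse rule of Lemma~\ref{lem:reverse}. Along buffers and jumps, we update it in the usual way. By that lemma and the Markov property, neither law is changed. Each stack remains a subsequence of its trajectory.

\paragraph{Comparison of the two algorithms.}
Assume (C1)--(C3). We claim that after each piece, the two stacks coincide once exceptional vertices are deleted, and that the same holds for the paths from the earlier starting points to their roots. We argue by induction over the pieces.

Consider a buffer, occupying the times $[s,s+2L]$, and the piece $Y$ that follows it. By (C3), the buffer does not hit the forest already built. A vertex of the stack that it visits has all its visits after $s-2L$, so the vertices above it are exceptional. Thus the buffer adds and removes only exceptional vertices. In the second algorithm, the exceptional vertex $Y_0$ is simply added to the stack.

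By (C3), $Y$ can hit either existing forest only at a non-exceptional vertex, and these vertices are the same in both forests. So $Y$ is stopped at the same time $e$ in both algorithms, and $e>4L$. There are two cases.
\begin{itemize}
\item Suppose that $Y[0,e]$ visits a vertex placed on one of the stacks at or before time $s$. By (C3), such vertices are not exceptional. So they are the same in both stacks, appear in the same order, and lie below all vertices added after time $s$. The vertex $z$ and the time $r$ of Lemma~\ref{lem:reverse} are therefore the same in both algorithms, and so is the new path $\RE(Y[r,e])$.
\item Otherwise, in each algorithm $z$ was added after time $s$. Then $z$ and the vertices above it are exceptional, and $r<2L$ by (C3). The path $\RE(Y[r,e])$ is obtained from $\RE(Y[2L,e])$ by continuing the erasure backwards through $Y[r,2L]$. By (C3), $Y$ visits the vertices of $Y[r,2L]$ only before time $4L$. So this continuation adds and removes only vertices of $Y[0,4L]$, which are exceptional. Up to exceptional vertices, both new paths equal $\RE(Y[2L,e])$.
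\end{itemize}
This proves the claim. In particular, the two spanned subforests induce the same partition of the $k+1$ starting points. When they are connected, corresponding distances differ by at most the number of exceptional vertices, which is $\cO_\bP(NL)$.

\paragraph{Removing the killing.}
The subtree of $\cT'$ spanned by $x'_1,\dots,x'_{k+1}$ has at most $R_{k+1}=\cO_\bP(N)$ jump edges. So it is intact in $\cF'_\alpha$ with a probability that tends to $1$ as $n\to\infty$ and then $\lambda\to0$. By the coupling, $x_1,\dots,x_{k+1}$ are connected in $\cF_\eta$ with a probability that tends to $1$ in the same limit. Since $\eta\tmix\le\lambda L/T\to0$, Corollary~\ref{cor:TV} allows us to replace $\cF_\eta$ by $\cT$. It remains to choose $\lambda$ small, and then $K$ large, in terms of $k$ and $\delta$.
\end{proof}

\section{Identifying the limit}\label{sec:identify}

We keep the notation of Section~\ref{sec:limit}. Moments of the masses $p_i$ are connection probabilities in $\cF_\eps$, and we estimate them by running Wilson's algorithm with independent stretches $X^1,X^2,\dots$ Write $i\sim j$ if $X^i_0$ and $X^j_0$ end up in the same component. Then
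\[
 \bE[\sigma^2]=\bP\big(X^2\text{ meets }\LE(X^1)\big),\qquad\bE\Big[\sum_ip_i^3\Big]=\bP(1\sim2\sim3),\qquad\bE[\sigma^4]=\bP(1\sim2,\ 3\sim4)\,.
\]
The \emph{intersection graph} of the first few stretches has an edge between $i$ and $j$ when $X^i$ meets $X^j$. If $i\sim j$, then $i$ and $j$ are connected in this graph.

\subsection{The Brownian case}

Let $G$ be the conditional probability, given $X^1$, that $X^2$ meets $X^1$. By \eqref{eq:stretch} and Lemma~\ref{lem:hub},
\begin{equation}\label{eq:G}
 \bE[G^r]\le C_rN^{-r-1}\,.
\end{equation}

\begin{lemma}\label{lem:moments}
We have $\bE[\sum p_i^3]\le3\bE[G^2]$ and $\Var(\sigma^2)\le16\bE[G^3]$. In particular, $\bE[\sigma^4]\le CN^{-4}$.
\end{lemma}

\begin{proof}
If $1\sim2\sim3$, then one of the three stretches meets the other two, which gives the first bound.

Suppose that $1\sim2$ and $3\sim4$, and that the intersection graph on $\{1,2,3,4\}$ is not connected. Then $X^2$ meets $\LE(X^1)$ and $X^4$ meets $\LE(X^3)$, an event of probability $\bE[\sigma^2]^2$. So $\Var(\sigma^2)$ is at most the probability that the intersection graph contains one of the $16$ trees on four vertices. A given star is present with probability $\bE[G^3]$. A given path is present with probability $\bE[G(X^1)G(X^2);\,X^1\text{ meets }X^2]$, which is at most $\bE[G^3]$ since $2xy\le x^2+y^2$.
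\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:brownian}]
Let $\kappa(A)$ be the probability that a stationary block meets $A$, and let $g:=\kappa(X[0,L])$. Thus $\bE[g]=I_2$ and $\bE[g^2]=I_3$.

\paragraph{Sufficiency.}
Dividing both stretches into blocks, $G$ is at most $C/(\eps L)$ times the sum of $\kappa$ over the blocks of $X^1$. The expected product of two terms of this sum is at most $I_3$ for equal or adjacent blocks, and at most $I_2(I_2+\sep(L))\le2I_2^2$ otherwise. Since $\eps L=N\sqrt{I_2}$,
\[
 \bE[G^2]\le C\big((\eps L)^{-3}I_3+(\eps L)^{-4}I_2^2\big)=C\big(N^{-3}I_3I_2^{-3/2}+N^{-4}\big)\,.
\]
Under \eqref{eq:criterion}, this is $o(N^{-3})$. By \eqref{eq:G}, also $\bE[G^3]\le(\bE[G^2]\bE[G^4])^{1/2}=o(N^{-4})$. Lemma~\ref{lem:moments} and Proposition~\ref{prop:sigma} now show that $p_1/\sigma\to0$ and $\sigma^2/\bE[\sigma^2]\to1$ in probability. By Theorem~\ref{th:main}, the tree $a^{-1}\bE[\sigma^2]^{1/2}\cdot\cT$ converges to the CRT.

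\paragraph{Necessity.}
Suppose that $I_3\ge\delta I_2^{3/2}$ along a subsequence, for some $\delta>0$. Constants may now depend on $\delta$. Put $\lambda:=\delta\sqrt{I_2}/10$. Since $\bE[g^2;g<5\lambda]\le5\lambda I_2$, we have $\bE[g^2;g\ge5\lambda]\ge\frac\delta2I_2^{3/2}$. As $\bE[g^4]\le CI_2^{5/2}$, the Cauchy--Schwarz inequality gives $\bP(g\ge5\lambda)\ge c\sqrt{I_2}$. Apply \eqref{eq:hub} with $j=2$ and a small enough constant $\beta$. We obtain a set $S$ such that
\[
 \kappa(S)\le C\sqrt{I_2}\qquad\text{and}\qquad\bP\big(\kappa(X[0,L]\cap S)\ge\lambda\big)\ge c\sqrt{I_2}\,.
\]
By the first bound, a stretch hits $S$ with probability at most $C/N$. By the second, two blocks meet in $S$ with probability at least $cI_2$. Lemma~\ref{lem:blocks}, with $m$ of order $1/(\eps L)$, shows that two stretches meet in $S$ with probability at least $cN^{-2}$.

Now apply Lemma~\ref{lem:LPS} after the first visits of $X^1$ and $X^2$ to $S$. Let $G^\circ$ be the conditional probability, given $X^1$, that $X^2$ meets $\LE(X^1)$. We get $\bE[G^\circ;\,X^1\text{ hits }S]\ge cN^{-2}$. By the Cauchy--Schwarz inequality,
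\[
 \bE\Big[\sum_ip_i^3\Big]\ge\bE[(G^\circ)^2]\ge cN^{-3}\,.
\]
On the other hand, $\sum p_i^3\le\min(p_1\sigma^2,\sigma^3)$. So for every $s>0$, H\"older's inequality and Lemma~\ref{lem:moments} give
\[
 \bE\Big[\sum_ip_i^3\Big]\le CN^{-3}\big(s+\bP(Np_1>s)^{1/4}\big)\,.
\]
Thus $\bP(Np_1>s)$ is bounded below for some $s>0$. Along this subsequence, every limit in Theorem~\ref{th:main} has $\bP(\theta_1>0)>0$.

When $\theta_1>0$, the first two cutpoints have the same joinpoint with positive probability. The root and the first three marked points then span a star, which almost surely does not happen in the CRT. A rescaling leading to the CRT would have to be of order $b$, since the limiting depth in Theorem~\ref{th:main} is almost surely positive and finite. So there is no such rescaling.
\end{proof}

\subsection{Chains with small transition probabilities}

\begin{proof}[Proof of Theorem~\ref{th:explicit}]
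Since $\pimax\le\omega$, Lemma~\ref{lem:depth} gives (H) with $L=L^*$. Put $\hat\pi:=\pi/\eps$ and $u:=\|\hat\pi\|$. By Theorem~\ref{th:main}, it suffices to show that $\eps a\to1$, and that $\sigma/u\to1$ and $p_i/u\to\theta_i$ in probability.

Seen from a visit to $x$, a stationary path consists of two independent \emph{legs} issued from $x$, one following $P$ and the other its time reversal. We do not count the visit itself as part of the legs. A leg with at most $L$ steps has a vector of expected numbers of visits with norm at most $L\sqrt\omega=o(1)$. This bounds the probability that it returns to $x$, and its square bounds the probability that two independent legs meet. For two blocks, count the pairs of times at which they are at the same vertex, with four disjoint legs avoiding that vertex. There is at most one such pair, so $I_2\sim(L+1)^2\|\pi\|^2$. Hence $u=T\|\pi\|/N$ is of order $1/N$.

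For a stretch, the expected number of visits to $x$ is $\hat\pi(x)$. Seen from such a visit, the two legs are killed independently at rate $\eps$. The vector of expected numbers of visits of such a leg has norm at most
\[
 \chi:=L\sqrt\omega+u+2\sum_{j>L}\sep(j)=o(1)\,.
\]
If the two legs are disjoint and avoid $x$, then $x$ survives loop-erasure. The same count as above gives
\begin{equation}\label{eq:first}
 \bP(x\in\LE(X^1))=(1+\cO(\chi))\hat\pi(x)\qquad\text{and}\qquad\bE[\sigma^2]=(1+\cO(\chi))u^2\,.
\end{equation}
Summing over $x$, we get $\bE[D]\sim1/\eps$. As $D\le\zeta+1$ and $\bP(D\ne\bar D)\to0$, also $a\sim1/\eps$.

Let $\varphi$ be the sum of $\hat\pi$ along a leg. It bounds the conditional probability that an independent stretch meets this leg. We have $\bE[\varphi]\le\chi u$ and, by the Markov property, $\bE[\varphi^2]\le\chi u^2+2(\chi u)^2$. If $1\sim2\sim3$, then either the three stretches have a common vertex, or two of them meet at a vertex and the third meets one of their four legs. If $1\sim2$ and $3\sim4$, then $X^1$ meets $X^2$ at some $x$. Moreover, either $X^3$ meets $X^4$, or both meet $X^1\cup X^2$ and at least one of them does so away from $x$. Summing over the meeting vertex,
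\begin{equation}\label{eq:higher}
 \bE\Big[\sum_ip_i^3\Big]\le\sum_x\hat\pi(x)^3+C\chi u^3,\qquad\bE[\sigma^4]\le u^4+C\chi u^4\,.
\end{equation}
With \eqref{eq:first}, this proves that $\sigma/u\to1$ in probability.

Let $v_i$ be the vertex with mass $\pi_i$, and let $q_i$ be the $\pi$-mass of its descendants in $\cF_\eps$, including itself. Then $\bE[q_i]\sim\hat\pi(v_i)$ by \eqref{eq:first}, and $\bE[q_i^2]\le\hat\pi(v_i)(\hat\pi(v_i)+2\chi u)$. So $q_i/u\to\theta_i$ in probability. For $i\ne j$, the common descendants of $v_i$ and $v_j$ have expected mass at most $2\chi u$.

Fix $K$. For a component with mass $uw$, let $J$ be the set of $i\le K$ such that it contains $v_i$, and let $w_*:=\max_{i\in J}\theta_i$, with $w_*=0$ if $J$ is empty. Up to errors $o_\bP(1)$, we have just shown that $w\ge\sum_{i\in J}\theta_i$, and this implies
\[
 w^3-\sum_{i\in J}\theta_i^3\ \ge\ w^3-w_*^2w\ \ge\ (w-w_*)^3\,.
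\]
By \eqref{eq:higher}, the sum of the left-hand side over all components has expectation at most $\sum_{i>K}\theta_i^3+o(1)$. Thus the maximum of $w-w_*$ over all components tends to $0$ in probability as $n\to\infty$ and then $K\to\infty$. So the vertices $v_i$ with $\theta_i>0$ lie asymptotically in distinct components, of masses $(\theta_i+o_\bP(1))u$, and there is no other component with mass of order $u$. This gives $p_i/u\to\theta_i$.
\end{proof}

\section{Uniform spanning trees}\label{sec:graphs}

In this section we prove Theorem~\ref{th:graphs}, by checking \eqref{eq:criterion} or its failure. Here $P$ is the lazy random walk on a connected simple graph, and $\tau:=\lceil\trel\rceil$. Recall that $\tmix=\cO(\tau\log n)$, so that $L^*=\cO(\tau\log^2n)$.

\subsection{The criterion in terms of the relaxation time}

\begin{lemma}\label{lem:relax}
If $L$ is a multiple of $\tau$ and $L\|\pi\|\le1/2$, then
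\[
 \frac{I_3(L)}{I_2(L)^{3/2}}\le C\Big(L\|\pi\|+\frac{\tau^2\pimax}{\sqrt{I_2(\tau)}}\Big)\,.
\]
\end{lemma}

\begin{proof}
Cut $X[0,L]$ into $m=L/\tau$ segments $B_i$ with $\tau$ steps. The operator $P^\tau$ contracts centered functions in $L^2(\pi)$ by a factor $1/2$. So for any function $f$, the correlation between $f(B_i)$ and $f(B_j)$ is at most $2^{1-|i-j|}$, and
\begin{equation}\label{eq:L2}
 \bE\Big[\Big(\sum_if(B_i)\Big)^2\Big]\le m^2\bE[f(B_1)]^2+5m\bE[f(B_1)^2]\,.
\end{equation}
Let $M$ be the number of pairs made of a segment of $X$ and a segment of $Y$ that meet. Put $y:=m\sqrt{I_2(\tau)}\le2L\|\pi\|\le1$, so that $\bE[M]=y^2$. Applying \eqref{eq:L2} to $Y$ and then to $X$, and using Lemma~\ref{lem:hub},
\[
 \bE[M^2]\le y^4+10m^3I_3(\tau)+25y^2\le Cy^2\,.
\]
Hence $I_2(L)\ge cy^2$. Next, \eqref{eq:L2} gives $I_3(L)\le\bE\big[\bE[M\mid X]^2\big]\le y^4+5m^3I_3(\tau)$. We conclude with the union bound $I_3(\tau)\le(\tau+1)^2\pimax I_2(\tau)$.
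\end{proof}

We also record a second moment estimate for regular graphs. Let $g_t:=\sum_{j=0}^tP^j$ and $F\subseteq V$. The number of $(i,j)\in[0,t]^2$ with $X_i=Y_j\in F$ has mean $(t+1)^2|F|/n^2$, and second moment at most $4(t+1)^2n^{-2}\sum_{x,y\in F}g_t(x,y)^2$. Therefore
\begin{equation}\label{eq:meet}
 \bP\big(X[0,t]\text{ meets }Y[0,t]\text{ in }F\big)\ge\frac{(t+1)^2|F|^2}{4n^2\sum_{x,y\in F}g_t(x,y)^2}\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:graphs}(i) and (ii)]
Let $L$ be the smallest multiple of $\tau$ that is at least $L^*$. In both cases $L^3\pimax\to0$. So (H) holds, and $L\|\pi\|\le L\sqrt{\pimax}\to0$.

For (i), the condition on the degrees reads $\pimax=o(\|\pi\|)$. Since $I_2(\tau)\ge\|\pi\|^2$, it implies \eqref{eq:criterion} by Lemma~\ref{lem:relax}. Conversely, let $v$ have mass $\pimax$. Then $\sum_{j\le L}P^j(v,v)\le(L+1)\pimax+\trel=\cO(1)$, so a block visits $v$ with probability at least $cL\pimax$. Thus $I_3(L)\ge c(L\pimax)^3$, while $I_2(L)\le(L+1)^2\|\pi\|^2$. So \eqref{eq:criterion} forces $\pimax=o(\|\pi\|)$.

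For (ii), we use the bound $P^j(x,x)\le1/n+C/\sqrt{j+1}$, which holds on every connected regular simple graph with an absolute constant $C$ (see, e.g., \cite{LO}). It gives
\[
 \sum_yg_\tau(x,y)^2=\sum_{i,j\le\tau}P^{i+j}(x,x)\le C\tau^{3/2}\,.
\]
By \eqref{eq:meet} with $F=V$, we get $I_2(\tau)\ge c\sqrt\tau/n$. The last term in Lemma~\ref{lem:relax} is then $\cO(\tau^{7/4}/\sqrt n)$, which tends to $0$ when $\tau=o(n^{2/7})$.
\end{proof}

\subsection{A regular graph with a hub}

\begin{proof}[Proof of Theorem~\ref{th:graphs}(iii)]
Let $k$ be a large even integer. Take two $3$-regular expanders, with vertex sets $E$ and $F$ of sizes $2k^6$ and $2k^4$. Replace each edge of the first by a path of length $k$. Join $k^3$ distinct vertices of $F$ to $k^3$ distinct vertices of $E$ by disjoint paths of length $k$. To make the graph $5$-regular, attach by single edges the required number of copies of a fixed graph whose degrees all equal $5$, except for one equal to $4$. (Such a graph is obtained from $K_7$ by removing a two-edge path and a matching of the four remaining vertices.) The number $n$ of vertices is of order $k^7$.

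\paragraph{The relaxation time.}
For a function $f$, let $\cE$ be the sum of $(f(x)-f(y))^2$ over all edges, and let $f_E,f_F$ be the averages of $f$ on $E$ and $F$. Expansion and the Cauchy--Schwarz inequality along the paths give
\[
 \sum_{x\in E}(f(x)-f_E)^2\le Ck\cE,\qquad\sum_{x\in F}(f(x)-f_F)^2\le C\cE\,.
\]
Summing over the connecting paths, we deduce $k^3(f_E-f_F)^2\le Ck\cE$, and so $\sum_{x\in F}(f(x)-f_E)^2\le Ck^2\cE$. On a path of length $k$ with an endpoint $x\in E$, the sum of $(f-f_E)^2$ is at most $Ck(f(x)-f_E)^2$ plus $Ck^2$ times the contribution of this path to $\cE$. The attached copies only change the constants. Altogether,
\begin{equation}\label{eq:poincare}
 \sum_{x\in V}(f(x)-f_E)^2\le Ck^2\cE\,,
\end{equation}
so that $\trel=\cO(k^2)=\cO(n^{2/7})$. By Lemma~\ref{lem:depth}, (H) holds with $L:=\lceil k^2\log^3k\rceil$.

\paragraph{An upper bound on $I_2$.}
Away from $F$, and ignoring the time spent in the attached copies, the distance from the walk to $E\cup F$ is a delayed reflected simple random walk on $\{0,\dots,k/2\}$. So from a vertex at distance at least $2k$ from $F$, the walk stays within distance $k$ of its starting point for $ck^2$ steps with probability at least $1/2$.

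Let $U$ be the $2k$-neighborhood of $F$. Partition $V\setminus U$ into $\cO(k^6)$ sets, each contained in one subdivided edge together with its attached copies. Let $S$ be $U$ or one of these sets, and let $S^+$ be its $k$-neighborhood. After hitting $S$, the walk stays in $S^+$ for $ck^2$ steps with probability at least $1/2$. Comparing with the expected time spent in $S^+$ during $2L$ steps, the probability $\kappa(S)$ that a block hits $S$ is at most $CL|S^+|/(nk^2)$. We have $|U^+|=\cO(k^4)$, and $|S^+|=\cO(k)$ for the other sets. Hence
\[
 \kappa(F)\le\kappa(U)\le CLk^{-5}\qquad\text{and}\qquad I_2(L)\le\sum_S\kappa(S)^2\le CL^2k^{-10}\,.
\]

\paragraph{A lower bound on $I_3$.}
As quadratic forms, $0\le g_L\le C(I-P+L^{-1}I)^{-1}$. So the eigenvalues of the restriction of $g_L$ to $F\times F$ are bounded, up to a constant, by the min-max values of the ratio
\[
 \frac{\sum_{x\in F}f(x)^2}{\cE+L^{-1}\|f\|^2}\,.
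\]
By \eqref{eq:poincare}, the numerator is at most $Ck^2\cE+2(|F|/n)\|f\|^2$, so the largest eigenvalue is $\cO(k^2)$. On the hyperplane $f_F=0$ the ratio is bounded, so all other eigenvalues are $\cO(1)$. Thus $\sum_{x,y\in F}g_L(x,y)^2=\cO(k^4)$, and \eqref{eq:meet} gives $\bE[\kappa(X[0,L]\cap F)]\ge cL^2k^{-10}$. By the Cauchy--Schwarz inequality,
\[
 I_3(L)\ge\frac{\bE[\kappa(X[0,L]\cap F)]^2}{\kappa(F)}\ge cL^3k^{-15}\ge cI_2(L)^{3/2}\,.
\]
Theorem~\ref{th:brownian} rules out the CRT, and its proof shows that $\bP(\theta_1>0)>0$ in every subsequential limit.
\end{proof}

\end{document}
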